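\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathfrak C}
\newcommand{\A}{\mathfrak A}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sub}{\prec_{\K}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Categoricity above an explicit threshold]{Upward categoricity above an explicit threshold in Abstract Elementary Classes}
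\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K$ be an abstract elementary class and let $\Lambda$ be the limit of the first $\omega$ fixed points of the beth function above $\LS(\K)$. We prove in ZFC that categoricity in $\lambda\geq\Lambda$ implies categoricity in every larger cardinal, provided that $\cf(\lambda)>\Lambda$, or $\K$ is categorical in at least one cardinal above $\lambda$, or $\K$ has amalgamation. In particular, above $\Lambda$ the Grossberg--VanDieren transfer from one successor needs neither tameness nor amalgamation nor joint embedding.

For tame classes with amalgamation, we deduce that their theorem holds without the successor hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Write $h(\nu)=\beth_{(2^\nu)^+}$. Much of the model theory of abstract elementary classes (AECs) has grown out of the following conjecture of Shelah.

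\begin{conjecture}\label{conj}
An AEC $\K$ that is categorical in some $\lambda\geq h(\LS(\K))$ is categorical in every $\kappa\geq h(\LS(\K))$.
\end{conjecture}

Our starting point is an upward transfer theorem of Grossberg and VanDieren. Recall that a class with amalgamation is \emph{$\chi$-tame} if Galois types over models are determined by their restrictions to submodels of cardinality $\chi$.

\begin{fact}[Theorem 5.2 of \cite{GrVa}]\label{gv}
Let $\K$ be a $\chi$-tame AEC with amalgamation, joint embedding and arbitrarily large models. If $\lambda>\LS(\K)$, $\lambda\geq\chi$ and $\K$ is categorical in $\lambda^+$, then $\K$ is categorical in every $\kappa\geq\lambda^+$.
\end{fact}

Later work removed some of these hypotheses at the price of others. Boney \cite{Bo} obtained tameness from a strongly compact cardinal. Vasey removed the successor hypothesis for tame classes with primes (see \cite{Va1}). Shelah and Vasey \cite{ShVa} proved eventual categoricity from a proper class of strongly compact cardinals, and Vasey \cite{Va3} proved Conjecture \ref{conj} for classes with amalgamation assuming that $2^\kappa<2^{\kappa^+}$ for all $\kappa$. The strongest general result in ZFC appears in a recent preprint of OpenAI.

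\begin{fact}[\cite{OA1}]\label{oa}
An AEC that is categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.
\end{fact}

By the axiom of replacement, Fact \ref{oa} gives a threshold, depending only on $\LS(\K)$, above which categoricity transfers. It gives no bound on this threshold, and it says nothing about a class known to be categorical in one specified cardinal. A companion paper \cite{OA2} shows that under CH the downward part of Conjecture \ref{conj} fails. Esp\'indola \cite{Es} had announced that conjecture in full; this conflicts with the example of \cite{OA2}, and we do not use his preprint.

We prove an upward transfer in ZFC above an explicit cardinal. Let $\mu_0<\mu_1<\cdots$ be the first $\omega$ cardinals $\mu>\LS(\K)$ with $\mu=\beth_\mu$, and put
\[
\Lambda=\Lambda(\K)=\sup_{j<\omega}\mu_j .
\]

\begin{theorem}\label{main}
Let $\K$ be an AEC categorical in some $\lambda\geq\Lambda(\K)$. Suppose that one of the following holds:
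\begin{enumerate}
\item[(a)] $\cf(\lambda)>\Lambda(\K)$;
\item[(b)] $\K$ is categorical in some $\lambda'>\lambda$;
\item[(c)] $\K$ has the amalgamation property.
\end{enumerate}
Then $\K$ is categorical in every $\kappa\geq\lambda$.
\end{theorem}

Case (a) includes every successor above $\Lambda$. So for $\lambda\geq\Lambda$ the conclusion of Fact \ref{gv} holds for \emph{every} AEC categorical in $\lambda^+$. Case (b) strengthens Fact \ref{oa}: two categoricity cardinals above an explicit bound do the work of a proper class of them. Our proof does not use Fact \ref{oa}. Combining case (c) with known downward transfers gives:

\begin{theorem}\label{ap}
Let $\K$ be an AEC with amalgamation and arbitrarily large models.
\begin{enumerate}
\item If $\K$ is categorical in some $\lambda\geq\Lambda(\K)$, then it is categorical in every $\kappa\geq h(h(\LS(\K)))$.
\item If $\K$ is $\chi$-tame, $\chi\geq\LS(\K)$, and $\K$ is categorical in some $\lambda>\chi$, then it is categorical in every $\kappa\geq\min\{\lambda,h(\chi)\}$.
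\end{enumerate}
\end{theorem}

Part (2) contains Fact \ref{gv} and covers the case $\lambda=\LS(\K)^+$ left open in \cite{GrVa}. Unlike Theorem \ref{main} and part (1), it could also be derived from Fact \ref{oa}, by the argument of Section \ref{s:ap}.

These results fall short of a complete answer in three ways. By Theorem \ref{main}, the categoricity cardinals $\geq\Lambda$ of an arbitrary AEC form the empty set, an end segment, or a single cardinal of cofinality less than $\Lambda$; we have not excluded the last possibility. Without amalgamation we prove no downward transfer. Finally, we do not know whether $\Lambda$ can be lowered to $h(\LS(\K))$ in Theorem \ref{main}.

The proof shows that every large model is the union of a system of models $M_s$, indexed by the finite subsets of an independent set of realizations of a minimal type, in which each $M_s$ is atomic over the earlier ones. This is the pattern of Shelah's work on excellence \cite{Sh87} and on stable systems \cite[XII]{Sh90}. From \cite[IV]{Sh09} we take the use of infinitary types at beth fixed points of cofinality $\omega$, and from \cite{Sh394} the derivation of locality from Ehrenfeucht--Mostowski models. Minimal types and Vaughtian pairs play the role they have in \cite{GrVa}. The proof in \cite{OA1} also works at cardinals of countable cofinality with locality, a compactness principle, isolation and finite systems.

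The step that gives our bound is Theorem \ref{step}. From isolated types at $\mu_{j+1}$ it produces an Ehrenfeucht--Mostowski representation of atomic models at $\mu_j$. Each model added to a finite system thus costs one fixed point, and $\omega$ fixed points suffice.

\section{Preliminaries}

We assume the basic theory of AECs, as in \cite{Ba}. Throughout, $\K$ is an AEC categorical in $\lambda\geq\Lambda$. We call the cardinals $\mu_j$ \emph{levels}. Each level has cofinality $\omega$ and is closed under $h$. The letter $\mu$ always denotes a level, and at level $\mu$ \emph{small} means of cardinality less than $\mu$. Tuples may be infinite, and we identify sets with enumerations of them.

\begin{definition}
A \emph{blueprint} is a functor $\Phi$ from linear orders with embeddings to $\K$ with $\K$-embeddings, satisfying the following. (We regard $\Phi(I)$ as a submodel of $\Phi(J)$ when $I\subseteq J$.)
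\begin{enumerate}
\item $\Phi(I)$ is the union of the $\Phi(w)$ for finite $w\subseteq I$.
\item $|I|\leq\|\Phi(I)\|\leq|I|+\sigma$ for a fixed $\sigma$ with $\LS(\K)\leq\sigma<\mu_0$.
\end{enumerate}
A \emph{part} of $\Phi$ is a subfunctor $A(I)\subseteq\Phi(I)$, with sets as values, that satisfies (1).
\end{definition}

We think of the elements of $\Phi(n)$ as terms. Every tuple in $\Phi(I)$ then has the form $\bar t(\bar u)$ with indices $\bar u$ from $I$. Its \emph{pattern} consists of $\bar t$ and the quantifier-free order type of $\bar u$.

\begin{fact}[Morley's method \cite{Mo}; see Appendix A of \cite{Ba}]\label{morley}
Let $\A$ be a structure in a language of cardinality at most $\rho$, with a named linear order $W$ of cardinality at least $h(\rho)$. Then there is an Ehrenfeucht--Mostowski template $\Xi$ with the following property. For each $m<\omega$ there is $W_m\subseteq W$ of cardinality $\rho$ such that, for $k\leq m$, every increasing $k$-tuple from $W_m$ generates in $\A$ a copy of $\Xi(k)$, with generators corresponding to generators.
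\end{fact}

We say that $\Xi(L)$ is obtained by \emph{stretching $\A$ along $W$}, and we write $X^*$ for the interpretation in $\Xi(L)$ of a named object $X$. Before stretching we always add functions to $\A$ so that every substructure $X$
\begin{itemize}
\item meets each named model in a $\K$-submodel (by Shelah's presentation theorem), and
\item meets each named $\Phi(J)$ or $A(J)$ in $\Phi(X\cap J)$ or $A(X\cap J)$ respectively (add the terms, and functions choosing indices for each element).
\end{itemize}
Now $\Xi(L)$ is a directed union of copies of substructures of $\A$. So stretching preserves named models, $\K$-inclusions and $\K$-embeddings, and $\Phi(J)^*=\Phi(J^*)$, $A(J)^*=A(J^*)$. Tuples named by constants keep their patterns. In particular, by stretching a model of cardinality $\lambda$ we may fix a blueprint $\Psi$ with $\sigma=\LS(\K)$.

\begin{remark}\label{cuts}
Let $S\subseteq J_0\subseteq J$ be linear orders, where $\A$ names $J_0$ and each point of $S$. Suppose that $J\setminus S$ realizes at most $\rho$ cuts over $S$, and that each of them contains a copy of $W$ inside $J_0$. Name these copies by functions on $W$, and stretch with any $L\supseteq J$. Each of the cuts then contains a copy of $J$, so $J$ embeds in $J_0^*$ over $S$.
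\end{remark}

\begin{notation}
A linear order is \emph{admissible} if it is a countable union of well-ordered subsets. An admissible order of cardinality $\mu$ contains a copy of every small ordinal.

For a linear order $I$, let $Q(I)$ be the set of finite sequences from $I+\omega$. Order it by letting $\eta<\zeta$ if $\eta$ properly extends $\zeta$ or is smaller at the first place where they differ. Between any two points $\eta<\zeta$ there is a copy of $I$, namely $\{\zeta^\frown\langle m,i\rangle\mid i\in I\}$ for large $m\in\omega$. If $I$ is admissible then so is $Q(I)$, because sequences of bounded length from a well-order are well-ordered. A blueprint $\Phi_0\circ Q$, or a part $A_0\circ Q$ of it, is called \emph{padded}.

A \emph{gap} of a subset $S$ of a well-order is a maximal convex set disjoint from $S$. For a subset $T$ of an ordinal $\theta$ and an infinite $\kappa$, let
\[
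T^{[\kappa]}=\{\sup X+\xi\mid X\subseteq T,\ \xi<\kappa\}\cap\theta .
\]
This set has cardinality at most $|T|+\kappa$. It contains $T$ and the first $\kappa$ points of every gap of every $S\subseteq T$. (If a gap is shorter than $\kappa$, its ``first $\kappa$ points'' are all of its points.)
\end{notation}

The three alternative hypotheses of Theorem \ref{main} are used only in the next proposition. Case (a) is due to Shelah \cite[IV.2.12]{Sh09}; see \cite{BoVa} for a discussion. A smaller and a larger model are played against each other for a similar purpose in \cite{OA1}.

\begin{proposition}\label{good}
Under any of (a), (b), (c), every $\K$-embedding between models of cardinality $\lambda$ is $L_{\infty,\Lambda}$-elementary.
\end{proposition}

\begin{proof}
In case (c), restrict to the models that can be jointly embedded with the model of cardinality $\lambda$. They form an AEC with amalgamation, joint embedding and no maximal models. In such a class, the model in a categoricity cardinal above the L\"owenheim--Skolem number is Galois-saturated \cite{Va2}. So if $M\sub N$ have cardinality $\lambda$, they are isomorphic over any smaller $\K$-submodel of $M$, which suffices.

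In case (a) put $\lambda'=\lambda$. We treat (a) and (b) together, showing by induction that each formula is absolute for $\K$-embeddings between models with cardinalities in $\{\lambda,\lambda'\}$. The only nontrivial step is $\psi(\bar x)=\exists\bar y\,\phi(\bar x,\bar y)$. Let $\nu=|\bar x\bar y|+\LS(\K)$ and $\Phi=\Psi\circ Q$. Since linear orders amalgamate, the induction hypothesis implies that the truth of $\phi$ in blueprint models of these cardinalities depends only on patterns. Say that $M\in\K_{\lambda'}$ is \emph{closed on} $Z\subseteq M$ if every tuple from $Z$ that satisfies $\psi$ in an extension of $M$ in $\K_{\lambda'}$ satisfies it in $M$. This property passes to extensions of $M$.

\begin{claim}
Let $M\in\K_{\lambda'}$ and $Z\subseteq M$, with $|Z|+\nu^+\leq\kappa<\lambda'$.
\begin{enumerate}
\item If $M=\Phi(\lambda')$ and $Z\subseteq\Phi(T)$, then every tuple from $Z$ that satisfies $\psi$ in $M$ has a witness in $\Phi(T^{[\kappa]})$.
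\item Some extension of $M$ in $\K_{\lambda'}$ is closed on $Z$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
For (1), let $S\subseteq T$ be the set of indices of the tuple, and move the other indices of a witness to the beginnings of their gaps. If (2) fails, there is a chain $\langle M_\alpha\mid\alpha<\kappa^+\rangle$ in $\K_{\lambda'}$ along which a new tuple from $Z$ comes to satisfy $\psi$ at each step. By categoricity and (1), a subset of the union of cardinality $\kappa$ contains witnesses for all these tuples. That subset lies in some $M_\alpha$, a contradiction.
\end{proof}

In case (a), build a chain $\langle M_\alpha\mid\alpha<\cf(\lambda)\rangle$ in $\K_\lambda$, writing each $M_\alpha$ as an increasing union of sets $Z_{\alpha,\beta}$, $\beta<\cf(\lambda)$, of cardinality less than $\lambda$. Take $M_{\beta+1}$ closed on $\bigcup_{\alpha\leq\beta}Z_{\alpha,\beta}$. As $\cf(\lambda)>\nu$, the union is closed on itself. By categoricity so is every model in $\K_\lambda$, as required.

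In case (b), build continuous chains $B_\alpha\sub M_\alpha$ for $\alpha<\nu^+$, with $B_\alpha\in\K_\lambda$ and $M_\alpha\in\K_{\lambda'}$. Take $M_{\alpha+1}$ closed on $B_\alpha$, identify it with $\Phi(\lambda')$, choose $T$ of cardinality $\lambda$ with $B_\alpha\subseteq\Phi(T)$, and put $B_{\alpha+1}=\Phi(T^{[\lambda]})$. Let $B=\bigcup_\alpha B_\alpha$.

Suppose that $B\sub N$, $\|N\|\in\{\lambda,\lambda'\}$ and $N\models\phi(\bar b,\bar c)$ with $\bar b\subseteq B$. Fix $\alpha$ with $\bar b\subseteq B_\alpha$. In the notation of that step, $\bar b\subseteq\Phi(S)$ for some $S\subseteq T$ with $|S|\leq\nu$. A point of $Q(\lambda')\setminus Q(S)$ extends some $\eta^\frown\langle\gamma\rangle$ with $\eta\in Q(S)$ and $\gamma\in\lambda'\setminus S$. If $\gamma_0$ is the first point in the gap of $\gamma$, then the points $\eta^\frown\langle\gamma_0,\xi\rangle$, $\xi\in T^{[\lambda]}$, lie in $Q(T^{[\lambda]})$ and realize the same cut over $Q(S)$. Represent $N$ as $\Psi(\|N\|)$, name $B_{\alpha+1}$, $\bar b$ and $\bar c$, and apply Remark \ref{cuts} to $Q(S)\subseteq Q(T^{[\lambda]})\subseteq Q(\lambda')$. We obtain a $\K$-embedding of $M_{\alpha+1}$ over $\bar b$ into some $N^*\in\K_{\lambda'}$. The pattern of $\bar b\bar c$ is unchanged, so $N^*\models\phi(\bar b,\bar c)$. Hence $M_{\alpha+1}\models\psi(\bar b)$, with a witness in $B_{\alpha+1}$.

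Thus $\psi$ is absolute between $B$ and its extensions. By categoricity the same holds for every model in $\K_\lambda$. For a model in $\K_{\lambda'}$, pass to a submodel of cardinality $\lambda$ containing the parameters.
\end{proof}

\emph{Until the end of Section \ref{s:main} we assume the conclusion of Proposition \ref{good}.}

An \emph{ambient model} is a model $\C$ of cardinality $\lambda$. The \emph{type} of a tuple of length less than $\Lambda$ is its $L_{\infty,\Lambda}$-type in an ambient model, and $\equiv_D$ denotes equality of types over $D$. An \emph{elementary map} is a type-preserving map between subsets of ambient models, of cardinality less than $\Lambda$. Ambient models are all isomorphic, and each type is defined in them by one formula. Hence an elementary map can be extended so that its domain, or its range, contains any given set of cardinality less than $\Lambda$. At level $\mu$, a map is \emph{locally elementary} if its restrictions to small sets are elementary. Unions of chains of elementary maps are not assumed to be elementary.

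By amalgamation of linear orders, the type of a tuple in $\Phi(I)$, $|I|=\lambda$, depends only on its pattern. Counting patterns in $\Psi(\lambda)$ shows, for $\LS(\K)\leq\kappa<\Lambda$, that there are at most $2^\kappa$ types of $\kappa$-tuples and that
\begin{equation}\label{stable}
\text{there are at most $\kappa$ types of elements over a set of cardinality $\kappa$.}
\end{equation}

When $|I|<\Lambda$ we use $\Phi(I+\lambda)$ as the ambient model of $\Phi(I)$. A tuple of infinite length $\nu$ then lies in $\Phi(S+\lambda)$ for some $S\subseteq I$ with $|S|\leq\nu$. We call $S$ a \emph{support} of the tuple, and we may regard the tuple as lying in $\Phi(J+\lambda)$ for any $J\supseteq S$. If $J\subseteq I$, every type over $\Phi(J)$ is realized in $\Phi(J+\lambda)$.

\begin{definition}
A model $M\sub\C$ of cardinality $\mu$ is \emph{saturated} if it realizes the type of every small tuple over every small subset of $M$.
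\end{definition}

A back and forth of length $\omega$ extends any small elementary map between two saturated models of cardinality $\mu$ to an isomorphism.

\begin{lemma}\label{basic}
\begin{enumerate}
\item An elementary map extends to an isomorphism between $\K$-submodels of the ambient models. In particular it takes $\K$-submodels to $\K$-submodels.
\item A map from a model $M\sub\C$ of cardinality $\mu$ into an ambient model is a $\K$-embedding iff it is locally elementary.
\item If $\Phi$ is a blueprint and $I$ is admissible of cardinality $\mu$, then $\Phi(I)$ is saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend the map $\omega$ times, making the domain and the range alternately $\K$-submodels.

(2) A locally elementary map on $M$ is a $\K$-embedding by (1) and the union axioms. Conversely, let $f:M\to\C=\Psi(\lambda)$ be a $\K$-embedding and let $\bar b\subseteq M$ be small. Name $f$, $\bar b$ and $f(\bar b)$, and stretch along an ordering of $M$ to cardinality $\lambda$. Both $f^*$ and the inclusion of $M^*$ in $\C^*$ preserve types, so $\bar b\equiv f(\bar b)$ in $\C^*$. The patterns are unchanged, so this holds in $\C$.

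(3) Consider a type of length at most $\nu$ over $\Phi(S)$, where $|S|\leq\nu<\mu$. Choose $R\subseteq I$ of order type $\nu^+$, and form $I'$ by inserting $\lambda$ immediately after $R$. The type is realized in $\Phi(I')$. Over $S$ and the old indices of the realization, a final segment of $R$ lies in the same cut as the inserted points. Move the new indices into that segment.
\end{proof}

\section{Locality of types}

In this section $\Phi=\Phi_0\circ Q$ is a padded blueprint and $A=A_0\circ Q$ is a padded part of it. Put $\chi(\nu)=h(2^{\nu+\sigma})$; this is small whenever $\nu$ is. The first lemma is our substitute for tameness.

\begin{lemma}\label{tame}
Let $|I|<\Lambda$ and let $\bar b,\bar b'$ have length at most $\nu$. If they have the same type over every subset of $A(I)$ of cardinality at most $\chi(\nu)$, then $\bar b\equiv_{A(I)}\bar b'$.
\end{lemma}

\begin{proof}
We may assume that $|I|>\chi(\nu)$ and that both tuples lie in $\C=\Phi_0(Q(I)+\lambda)$. Let $S$ consist of their indices in $Q(I)$, together with all points of $Q(I)$ that are alone in their cut over those indices. Then $|S|\leq2^{\nu+\sigma}$. There are at most $2^{\nu+\sigma}$ remaining cuts, and each contains a copy of $I$. Fix $W\subseteq I$ of cardinality $\chi(\nu)$, and let $J_0$ consist of $S$ and one copy of $W$ in each of these cuts.

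By hypothesis and Lemma \ref{basic}(1), there are $N\sub\C$ containing $\Phi_0(J_0)\cup\bar b$ and a $\K$-embedding $g:N\to\C$ that fixes $A_0(J_0)$ and sends $\bar b$ to $\bar b'$. Name these objects and stretch to cardinality $\lambda$ as in Remark \ref{cuts}, with $J=Q(I)$. Since $N^*$ has cardinality $\lambda$, the map $g^*$ preserves types. So $\bar b$ and $\bar b'$ have the same type over the copy of $A(I)$ inside $A_0(J_0^*)$. The patterns of $\bar b\bar b'$ over this copy and over $A(I)$ are the same.
\end{proof}

The second lemma is a weak form of compactness.

\begin{lemma}\label{heir}
Let $\LS(\K)\leq\chi<\Lambda$ and $|C|<\Lambda$. Let $f:C\to\C$ be elementary on all sets of cardinality at most $2^\chi$. For every $\bar b$ of length at most $\chi$ there is $\bar b'$ such that $\bar b'f(\bar e)\equiv\bar b\bar e$ for all $\bar e\in{}^\chi C$.
\end{lemma}

\begin{proof}
Write $\C=\Psi(\lambda)$. Take an elementary submodel $Y$ of a large $H(\theta)$ that contains the data, includes $2^\chi$, has cardinality $2^\chi$, and is closed under $\chi$-sequences. Extend $f\restriction(C\cap Y)$ to $\bar b$, and let the image of $\bar b$ be $\bar s(\bar z)$. For each index $z$ in $\bar z$, let $\hat z$ be the least ordinal of $Y$ that is at least $z$. If $z\in Y$ put $z'=z$. Otherwise let $z'$ be a new point below $\hat z$ and above all ordinals less than $\hat z$, the new points being ordered as the $z$'s are. This defines an order $I\supseteq\lambda$. Let $\bar b'=\bar s(\bar z')\in\Psi(I)$.

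Let $\bar e\in{}^\chi C$ and $f(\bar e)=\bar t(\bar u)$. The sequence of the $\hat z$'s, the order type of $\bar u$ over it, the terms $\bar t$ and the $\equiv$-class of $\bar b\bar e$ all belong to $Y$. So there are $\bar e_1,\bar u_1\in Y$ such that $f(\bar e_1)=\bar t(\bar u_1)$, $\bar b\bar e_1\equiv\bar b\bar e$, and $\bar u_1$ has the same order type as $\bar u$ over the $\hat z$'s. Then $\bar z'\bar u$ and $\bar z\bar u_1$ have the same order type. Therefore
\[
\bar b'f(\bar e)\equiv\bar s(\bar z)f(\bar e_1)\equiv\bar b\bar e_1\equiv\bar b\bar e .
\]
Finally, realize the type of $\bar b'$ over $f(C)$ in $\C$.
\end{proof}

\begin{proposition}[Extension]\label{ext}
Let $|I|=\mu$ and let $\bar c$ be small. A locally elementary map $f$ on $A(I)\cup\bar c$ extends to a locally elementary map whose domain and range contain any given sets of cardinality at most $\mu$.
\end{proposition}

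\begin{proof}
Let $\bar b\supseteq\bar c$ be small, of length $\nu$. Lemma \ref{heir} gives $\bar b'$, extending $f(\bar c)$, with $\bar b'f(\bar e)\equiv\bar b\bar e$ for all $\bar e\subseteq A(I)$ of length $\chi(\nu)$. For small $J\subseteq I$, extend $f\restriction A(J)$ so that $\bar b'$ is in its range. By Lemma \ref{tame}, the preimage of $\bar b'$ has the same type as $\bar b$ over $A(J)$. Hence $f\cup(\bar b\mapsto\bar b')$ is locally elementary. Applying Lemma \ref{heir} to $f^{-1}$ instead, we can add any small set to the range in the same way.

Do this $\omega$ times, alternating between domain and range, so that the final domain and range contain the given sets and are unions of chains of small $\K$-submodels. The result is an isomorphism between $\K$-submodels of cardinality at most $\mu$, and we may arrange that the cardinality is $\mu$. It is locally elementary by Lemma \ref{basic}(2).
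\end{proof}

\section{Isolated types and atomic models}

The aim of this section is to find blueprints for atomic models.

\begin{definition}
Fix a level $\mu$. A small set $D\subseteq C$ \emph{isolates} a small tuple $\bar b$ over $C$ if every $\bar b'\equiv_D\bar b$ has the same type as $\bar b$ over each small subset of $C$.

Let $N\supseteq C$ be a model of cardinality $\mu$. It is \emph{atomic} over $C$ if all its small tuples are isolated over $C$. It is \emph{primary} over $C$ if it is an increasing union of small sets $C_m$, $m<\omega$, each isolated over $C$, and is also a directed union of $\K$-submodels each of which lies in some $C_m$.
\end{definition}

Atomic models are primary. The following facts come directly from the extension property of elementary maps.

\begin{remark}\label{iso}
Suppose that $D$ isolates $\bar b$ over $C$.
\begin{enumerate}
\item $D$ isolates every subtuple of $\bar b$ over $C$.
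\item If $f$ is locally elementary on $C'$, where $D\subseteq C'\subseteq C$, and $\bar b'f(D)\equiv\bar bD$, then $f\cup(\bar b\mapsto\bar b')$ is locally elementary and $f(D)$ isolates $\bar b'$ over $f(C')$.
\item If $C'\supseteq C$ and every small subset of $C'$ can be mapped into $C$ by an elementary map fixing $D$, then $D$ isolates $\bar b$ over $C'$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{prime}
Let $f:C\to C'$ be a locally elementary bijection.
\begin{enumerate}
\item If $N$ is primary over $C$ and $N'\supseteq C'$ is saturated or ambient, then $f$ extends to a $\K$-embedding of $N$ into $N'$.
\item If $N,N'$ are saturated and are atomic over $C,C'$ respectively, then $f$ extends to an isomorphism of $N$ onto $N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $g_m:C_m\to N'$ and $f\cup g_m$ is locally elementary. Let $D$ isolate $C_{m+1}$, and extend $g_m\cup f\restriction D$ to $C_{m+1}$ with values in $N'$. By Remark \ref{iso}(2) this gives $g_{m+1}$. The union of the $g_m$ is a $\K$-embedding by Lemma \ref{basic}(1) and the union axioms. For (2), go back and forth.
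\end{proof}

\begin{definition}
A padded part $A$ of a padded blueprint $\Phi$ is \emph{well behaved at} $\mu$ if the following hold.
\begin{enumerate}
\item[(W1)] Let $\langle J_\alpha\mid\alpha<\delta\rangle$ be an increasing chain of well-orders of cardinality $\mu$ whose union is a well-order of cardinality $\mu$. If $f_\alpha:A(J_\alpha)\to\C$ are increasing locally elementary maps fixing $A(\emptyset)$, then their union is locally elementary.
\item[(W2)] For admissible $I,J$ of cardinality $\mu$, there is a locally elementary bijection from $A(I)$ onto $A(J)$.
\item[(W3)] For admissible $I\subseteq J$ of cardinality $\mu$, every small subset of $A(J)$ can be mapped into $A(I)$ by an elementary map fixing any given small subset of $A(I)$.
\end{enumerate}
\end{definition}

\begin{proposition}[Density of isolated types]\label{dense}
Assume (W1) at $\mu$. Let $\bar b$ have length at most $\nu$, where $\nu$ is infinite, and let $\chi(\nu)\leq\chi<\mu$. Let $I$ be the ordinal $\mu\cdot\chi^+$, and let $S_0\subseteq I$ with $|S_0|\leq\chi$. Then some realization of the type of $\bar b$ over $A(S_0)$ is isolated over $A(I)$.
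\end{proposition}

\begin{proof}
Suppose not. For $\alpha\leq\nu^+$ we construct
\begin{enumerate}
\item an increasing continuous chain of sets $S_\alpha\subseteq I$ with $|S_\alpha|\leq\chi$;
\item decreasing nonempty final segments $R_\alpha$ of $I$, with $R_\alpha$ above $S_\alpha$;
\item locally elementary maps $f_\alpha$ on $A(S_\alpha\cup R_\alpha)$ such that $f_0=\id$ and, for $\alpha<\beta$, the maps $f_\alpha$ and $f_\beta$ agree on $A(S_\alpha\cup R_\beta)$.
\end{enumerate}
At limit stages intersect the $R_\alpha$ and use (W1). Given $f_\alpha$, Proposition \ref{ext} provides $\bar b_\alpha$ such that $f_\alpha\cup(\bar b_\alpha\mapsto\bar b)$ is locally elementary. We may take $\bar b_\alpha$ to have a support $T_\alpha\subseteq S_\alpha\cup R_\alpha$ of cardinality at most $\nu$. Since $\bar b_\alpha\equiv_{A(S_0)}\bar b$, it is not isolated over $A(I)$.

For the successor step, choose a small cofinal $Y\subseteq I$ that contains $S_\alpha$ and realizes every order type over $S_\alpha\cup T_\alpha$ of a $\chi$-sequence from $I$. As $A(Y)$ does not isolate $\bar b_\alpha$, Lemma \ref{tame} gives $\bar b'\equiv_{A(Y)}\bar b_\alpha$ and a tuple $\bar e=\bar t(\bar u)$ of length $\chi$, with terms from $A$, such that $\bar b'\bar e\not\equiv\bar b_\alpha\bar e$. Take $\bar u'\subseteq Y$ with the same order type as $\bar u$ over $S_\alpha\cup T_\alpha$, and put $\bar e'=\bar t(\bar u')$. Then
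\[
\bar b'\bar e'\equiv\bar b_\alpha\bar e'\equiv\bar b_\alpha\bar e\not\equiv\bar b'\bar e .
\]
Let $S_{\alpha+1}=S_\alpha\cup\bar u\cup\bar u'$. Take $R_{\alpha+1}\subseteq R_\alpha$ above $S_{\alpha+1}$, $T_\alpha$ and a support of $\bar b'$. Any $\chi$ points of $R_{\alpha+1}$ can be moved into $Y\cap R_{\alpha+1}$ preserving their order. So, by Lemma \ref{tame}, $\bar b'$ and $\bar b_\alpha$ have the same type over $A(S_\alpha\cup R_{\alpha+1})$. The restriction of $f_\alpha$ to this set, together with $\bar b'\mapsto\bar b$, is therefore locally elementary. Extend it by Proposition \ref{ext} to obtain $f_{\alpha+1}$. We have arranged that
\begin{equation}\label{split}
\bar bf_{\alpha+1}(\bar e)\not\equiv\bar bf_{\alpha+1}(\bar e').
\end{equation}

Now let $\delta=\nu^+$. Then $T_\delta\subseteq S_\alpha\cup R_\delta$ for some $\alpha<\delta$. The sequences $\bar u,\bar u'$ chosen at step $\alpha$ have the same order type over $S_\alpha\cup R_\delta$. Hence $\bar b_\delta\bar e\equiv\bar b_\delta\bar e'$, contradicting \eqref{split}.
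\end{proof}

\begin{corollary}\label{dense2}
If $A$ is well behaved at $\mu$ and $I$ is admissible of cardinality $\mu$, then every type of a small tuple over a small subset of $A(I)$ has a realization that is isolated over $A(I)$.
\end{corollary}

\begin{proof}
Take $\chi$ large enough, and transfer the problem to $\mu\cdot\chi^+$ by (W2) and Remark \ref{iso}(2).
\end{proof}

For the rest of this section, fix $j$, put $\mu'=\mu_{j+1}$, and assume that $A$ is well behaved at every level up to and including $\mu'$. We first show that isolation depends only on the pattern of a tuple, provided there is enough room around its support.

\begin{lemma}\label{shrink}
Let $I$ be a well-order of cardinality $\mu'$, and let $\bar b$ be isolated over $A(I)$ at level $\mu'$. Suppose that $\bar b$ and its support $S$ have cardinality at most $\nu$, where $\aleph_0\leq\nu<\mu'$. Let $Y$ consist of $S$ and the first $\chi(\nu)^+$ points of each gap of $S$ in $I$. Then $A(Y)$ isolates $\bar b$ over $A(J)$, for every admissible $J\supseteq Y$ with $|J|\leq\mu'$.
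\end{lemma}

\begin{proof}
Let $\bar b'\in\Phi(J+\lambda)$ have support $S'$, with $|S'|\leq\nu$, and suppose that $\bar b'\equiv_{A(Y)}\bar b$. Amalgamate $I$ and $J$ over $Y$ by inserting the rest of each gap immediately after its first $\chi(\nu)^+$ points. The result $J'$ is admissible. Each inserted block lies in the same cut over $S\cup S'$ as a final segment of those $\chi(\nu)^+$ points. So any $\chi(\nu)$ points of $I$ can be moved into $Y$ preserving their order type over $S\cup S'$. By Lemma \ref{tame}, $\bar b'\equiv_{A(I)}\bar b$. By (W3) and Remark \ref{iso}(3), the two tuples have the same type over all subsets of $A(J')$ of cardinality less than $\mu'$.
\end{proof}

Note that $A(Y)$ is small at every level above $\nu$.

\begin{proposition}\label{atomic}
Let $\mu\leq\mu_j$ and let $I$ be admissible of cardinality $\mu$. Every primary model over $A(I)$ is atomic over $A(I)$.
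\end{proposition}

\begin{proof}
Fix an infinite $\nu<\mu$. It suffices to find a well-order $J$ of cardinality $\mu$, a saturated model $B$ of cardinality $\mu$, and a locally elementary $f:A(J)\to B$ such that all $\nu$-tuples from $B$ are isolated over $f(A(J))$. Indeed, by (W2) and Lemma \ref{prime}, a primary model over $A(I)$ then has a $\K$-embedding into $B$ taking $A(I)$ onto $f(A(J))$. This embedding is locally elementary, so all $\nu$-tuples of the primary model are isolated.

Work in $\Phi(\mu'+\lambda)=\Phi(\lambda)$. For $\alpha\leq\nu^+$ we build increasing continuous chains of sets $J_\alpha\subseteq\mu'$ and ordinals $\gamma_\alpha$, all of cardinality $\mu$, and of locally elementary maps $f_\alpha:A(J_\alpha)\to\Phi(\gamma_\alpha)$. Begin with $J_0=\gamma_0=\mu$ and $f_0=\id$. At limits use (W1).

Given $f_\alpha$, Proposition \ref{ext} yields a $\K$-embedding $k$ of $\Phi(\gamma_\alpha)$ with $k\circ f_\alpha=\id$. Its image is small at level $\mu'$. By Corollary \ref{dense2} we may move this image over $A(J_\alpha)$ so that it is isolated over $A(\mu')$ at that level. Let $T\subseteq\mu'$ be a support of the image, of cardinality $\mu$, and put $J_{\alpha+1}=J_\alpha\cup T^{[\mu]}$. Apply Proposition \ref{ext}, for the part $\Phi$ itself, to extend $k$ to a locally elementary map $p$ whose range contains $A(J_{\alpha+1})$. After collapsing the indices of its domain to an ordinal, we may assume that the domain lies in some $\Phi(\gamma_{\alpha+1})$. Let $f_{\alpha+1}=p^{-1}\restriction A(J_{\alpha+1})$.

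Let $J$, $f$ and $B=\Phi(\gamma_{\nu^+})$ be the objects at stage $\nu^+$. A $\nu$-tuple $\bar b$ from $B$ lies in some $\Phi(\gamma_\alpha)$. In the notation of step $\alpha$, the tuple $k(\bar b)$ is isolated over $A(\mu')$ and has a support of cardinality at most $\nu$ inside $T$. The set $Y$ of Lemma \ref{shrink} lies in $J_{\alpha+1}$, and $A(Y)$ isolates $k(\bar b)$ over $A(J)$. Since $p$ is locally elementary, $\bar bf(A(Y))\equiv k(\bar b)A(Y)$. By Remark \ref{iso}(2), $\bar b$ is isolated over $f(A(J))$.
\end{proof}

Stretching need not preserve the isolation of infinite tuples. It does so for tuples built from terms of bounded arity, and by Proposition \ref{atomic} this is enough.

\begin{theorem}\label{step}
There are functors $L\mapsto J^*(L)$ and $L\mapsto\lambda^*(L)$ on linear orders such that $\Phi^*(L)=\Phi(J^*(L)+\lambda^*(L))$ is a blueprint, and there is a part $N^*$ of $\Phi^*$ with $N^*(L)\sub\Phi^*(L)$, for which the following holds. If $\mu\leq\mu_j$ and $L$ is admissible of cardinality $\mu$, then $J^*(L)$ is admissible of cardinality $\mu$ and $N^*(L)$ is atomic over $A(J^*(L))$.
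\end{theorem}

\begin{proof}
Let $\kappa=h(\mu_j)<\mu'$. We construct well-orders $S_0\subseteq S_1\subseteq\cdots$ and models $B_0\sub B_1\sub\cdots$, all of cardinality $\kappa$, such that
\begin{enumerate}
\item $B_m\sub\Phi(S_m+\lambda)$ and $A(S_m)\subseteq B_{m+1}$;
\item at level $\mu'$, $B_m$ is isolated over $A(I_m)$ for some well-order $I_m\supseteq S_m$ of cardinality $\mu'$;
\item for each $s\in S_m\cup\{\infty\}$ there is an order embedding $e_m(s,\cdot)$ of $\kappa$ into $S_{m+1}$, with range below $s$ and above all smaller points of $S_m$.
\end{enumerate}
Corollary \ref{dense2} gives $B_0$ and $S_0$. Given $B_m$, form $I_{m+1}$ from $S_m$ by inserting a copy of $\mu'$ immediately below each point and at the top. By Lemma \ref{shrink}, some $D$ isolates $B_m$ over $A(I_{m+1})$. Take a model of cardinality $\kappa$ containing $B_m\cup A(S_m)$. By Corollary \ref{dense2} it has a copy over $D\cup A(S_m)$ that is isolated over $A(I_{m+1})$. By Lemma \ref{tame}, the image of $B_m$ in this copy has the same type as $B_m$ over $A(I_{m+1})$. So we may move the copy over $A(I_{m+1})$ to make that image $B_m$ itself. Call the result $B_{m+1}$. Let $S_{m+1}$ consist of $S_m$, a support of $B_{m+1}$, and the first $\kappa$ points of each inserted block.

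Put $J=\bigcup_mS_m$ and $N=\bigcup_mB_m$, so that $A(J)\subseteq N\sub\Phi(J+\lambda)$. Let $\A$ name these objects, the order $\lambda$, all the $S_m$, $\Phi(S_m+\lambda)$, $B_m$ and $e_m$, and an injection of $W=\kappa$ into $B_0$. The language has cardinality $\sigma$. Stretch along $W$, with $\rho=\mu_j$ in Fact \ref{morley}. This defines $J^*$, $\lambda^*$ and $N^*$.

Let $L$ be admissible of cardinality $\mu\leq\mu_j$. Then $J^*$ and $N^*$ have cardinality $\mu$, and $A(J^*)\subseteq N^*$. Write $L$ as an increasing union of small well-orders $L_m$, and put
\[
H_m=\bigcup\{\Xi(w)\mid w\subseteq L_m,\ |w|\leq m\},\qquad C_m=B_m^*\cap H_m .
\]
An order embedding of $L_m$ into $W_{2m}$ induces a map $\pi:H_m\to\A$ that is a partial isomorphism on the union of any two of these $\Xi(w)$. In particular $\pi$ is injective and preserves the order on indices. So $S=S_m^*\cap H_m$ is well-ordered. As $m$ varies these sets cover $J^*$, which is therefore admissible.

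\begin{claim}
$C_m$ is isolated over $A(J^*)$ at level $\mu$.
\end{claim}

\begin{proof}[Proof of the claim]
The tuple $\pi(C_m)$ lies in $B_m$, so it is isolated over $A(I_m)$. It has support $\pi(S)$ and is given by the same terms of $\Phi$ as $C_m$, with indices in the same order. Identify $S$ with $\pi(S)$. Then $C_m$ and $\pi(C_m)$ have the same type over $\Phi(J^*)$. For each $s\in S\cup\{\infty\}$, the function $e_m^*(s,\cdot)$ embeds $L$, and hence every small ordinal, into $J^*$ below $s$ and above all smaller points of $S$. So the set $Y$ that Lemma \ref{shrink} attaches to $\pi(C_m)$ embeds in $J^*$ over $S$, and that lemma applies.
\end{proof}

Now $N^*$ is the increasing union of the $C_m$. It is also the directed union of the models $B_k^*\cap\Xi(w)$, for $k<\omega$ and finite $w\subseteq L$, and each of these lies in some $C_m$. Thus $N^*$ is primary over $A(J^*)$, and Proposition \ref{atomic} shows that it is atomic.
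\end{proof}

\section{Minimal types and atomic systems}

\begin{remark}\label{many}
Let $I<\Lambda$ be a limit ordinal and let $b=t(\bar u,\bar v)\in\Phi(I+\lambda)$, with $\bar u$ in $I$ and $\bar v$ in $\lambda$. If $b\in\Phi(I)$, or if two successive copies of $\bar v$ give the same element, then $b=t(\bar u,\bar v')$ for all sufficiently high copies $\bar v'$ of $\bar v$ in $I$. Consequently:
\begin{enumerate}
\item if $J\subseteq I$ is cofinal, then $\Phi(J+\lambda)\cap\Phi(I)=\Phi(J)$;
\item if $b\notin\Phi(I)$, then its type over $\Phi(I)$ has $\lambda$ realizations in $\Phi(I+\lambda)$.
\end{enumerate}
\end{remark}

\begin{proposition}[Existence of a minimal type]\label{minimal}
There are a set $D_*$ with $|D_*|<\mu_0$ and a type of an element over $D_*$ whose set $P$ of realizations has the following properties. In every ambient model containing $D_*$, $|P|\geq\Lambda$. If $M\supseteq D_*$ is saturated, at any level, then all elements of $P\setminus M$ have the same type over each small subset of $M$.
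\end{proposition}

\begin{proof}
Let $A=\Phi=\Psi\circ Q$, which satisfies (W1) by Lemma \ref{basic}(2). Run the proof of Proposition \ref{dense} at level $\mu_0$ for a single element outside $\Phi(I)$, allowing only elements outside $\Phi(I)$ in the definition of isolation. The fixed element stays outside the range of each $f_\alpha$, so by Remark \ref{many}(1) each $b_\alpha$ is outside $\Phi(I)$ and the argument goes through. We obtain $b\notin\Phi(I)$ and a small $D_*\subseteq\Phi(I)$ such that every $b'\equiv_{D_*}b$ outside $\Phi(I)$ has the same type as $b$ over all small subsets of $\Phi(I)$. Let $P$ be given by the type of $b$ over $D_*$. The assertion about $|P|$ follows from Remark \ref{many}(2).

Let $c,d\in P\setminus M$. If $\|M\|=\mu_0$, take an isomorphism of $\Phi(I)$ onto $M$ over $D_*$, and pull $c$ and $d$ back by Proposition \ref{ext}. The preimages lie in $P\setminus\Phi(I)$, which gives the result. If $\|M\|=\mu>\mu_0$, then $M\cong\Phi(\mu)$, so every subset of $M$ of cardinality $\chi(1)$ lies with $D_*$ in a saturated submodel of cardinality $\mu_0$. Thus $c$ and $d$ have the same type over all such subsets. Pull them back over $\Phi(\mu)$ and apply Lemma \ref{tame}.
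\end{proof}

From now on all models and parameter sets contain $D_*$, and all maps fix it. Fix a level $\mu$, and let $B$ be small. An element $a\in P$ is \emph{generic over} $B$ if it lies outside some saturated model of cardinality $\mu$ containing $B$. A finite tuple is generic over $B$ if each entry is generic over $B$ and the preceding entries. A family is \emph{independent over} $M$ if its finite subtuples are generic over all small subsets of $M$.

\begin{lemma}\label{generic}
Genericity is preserved by elementary maps, by passing to subtuples and by permuting entries. Any two generic $n$-tuples over $B$ have the same type over $B$.
\end{lemma}

\begin{proof}
An elementary map extends to the witnessing models, and the assertion on subtuples is clear. If $M,M'$ witness that $a,a'$ are generic over $B$, then both elements have the same type over $B$ as any element of $P\setminus(M\cup M')$. Uniqueness for tuples follows by induction.

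For permutations it suffices to reverse a generic pair. Take distinct $a_\alpha$, $\alpha<\mu^+$, generic over $B$. Since $|P|>\mu^+$, some $b$ is generic over each $Ba_\alpha$. A saturated model of cardinality $\mu$ containing $Bb$ omits some $a_\alpha$. Then both $(a_\alpha,b)$ and $(b,a_\alpha)$ are generic over $B$, and uniqueness finishes the proof.
\end{proof}

\begin{definition}
Let $\Sigma$ be a nonempty family of finite subsets of a set $X$, closed under subsets. An \emph{atomic system} on $\Sigma$ consists of saturated models $M_s$, $s\in\Sigma$, of cardinality $\mu$ and a family $\bar a=\langle a_i\mid i\in X\rangle$ independent over $M_\emptyset$, such that for $s\neq\emptyset$ the model $M_s$ contains, and is atomic over,
\[
A_s=\{a_i\mid i\in s\}\cup\bigcup_{t\subsetneq s}M_t .
\]
\end{definition}

\begin{proposition}\label{systems}
Let $(M_s)_{s\in\Sigma},\bar a$ be an atomic system with $X$ finite.
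\begin{enumerate}
\item Given $w\subseteq X$ and small sets $E_s\subseteq M_s$, there is an elementary map $g$ on $\bar a\cup\bigcup_sE_s$ with $g(E_s)\subseteq M_{s\cap w}$ for all $s$. It fixes $E_s$ for $s\subseteq w$, fixes $a_i$ for $i\in w$, and sends the other $a_i$ into $M_\emptyset$.
\item Let $f_s:M_s\to\C$ be $\K$-embeddings with $f_t\subseteq f_s$ for $t\subseteq s$. Let $\bar a'$ be independent over $f_\emptyset(M_\emptyset)$, with $f_s(a_i)=a_i'$ for $i\in s$. Then $(\bar a\mapsto\bar a')\cup\bigcup_sf_s$ is a locally elementary map.
\item Every small tuple from $\bar a\cup\bigcup_sM_s$ is isolated over $M_\emptyset\cup\bar a$.
\item Let $(M_s')_{s\in\Sigma},\bar a$ be an atomic system with $M_s\sub M_s'$. Given small $D_s\subseteq M_s$ and $E_s\subseteq M_s'$, there is an elementary map that fixes $\bar a\cup\bigcup_sD_s$ and sends each $E_s$ into $M_s$.
\end{enumerate}
\end{proposition}

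\begin{proof}
We use induction on $|\Sigma|$. Suppose that $\Sigma=\{\emptyset\}$. For (1), realize in $M_\emptyset$ the type of $\langle a_i\mid i\notin w\rangle$ over $E_\emptyset$. For (4), realize in $M_\emptyset$ the type of $E_\emptyset$ over $D_\emptyset$. The resulting maps are elementary by Lemma \ref{generic}, which with Lemma \ref{basic}(2) also gives (2). Part (3) is trivial.

Now let $s\neq\emptyset$ be maximal in $\Sigma$, and put $C=\bar a\cup\bigcup_{t\neq s}M_t$. Part (1) for $\Sigma\setminus\{s\}$, with $w=s$, maps any small subset of $C$ into $A_s$ over any small subset of $A_s$. By Remark \ref{iso}(3),
\begin{equation}\label{tv}
\text{a set that isolates a tuple over $A_s$ isolates it over $C$.}
\end{equation}

For (1), let $D\subseteq A_s$ isolate $E_s$. Enlarge the $E_t$, $t\subsetneq s$, so that with the $a_i$, $i\in s$, they cover $D$. Take $g$ from the induction hypothesis. If $s\subseteq w$, then $g$ fixes $D$, and we extend it by the identity on $E_s$. Otherwise $g(D)\subseteq M_{s\cap w}$, and by saturation we extend $g\restriction D$ to $E_s$ with values in $M_{s\cap w}$. In both cases the whole map is elementary by \eqref{tv} and Remark \ref{iso}(2). The same two facts give (2), because $f_s$ is locally elementary.

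For (3), let $\bar b\subseteq M_s$ and $\bar e\subseteq C$ be small, where $\bar e$ includes a set isolating $\bar b$ over $C$. By induction some $D$ isolates $\bar e$ over $M_\emptyset\cup\bar a$. Suppose that $\bar b'\bar e'\equiv_D\bar b\bar e$ and that $E\subseteq M_\emptyset\cup\bar a$ is small. There is an elementary map $g$ over $E$ with $g(\bar e')=\bar e$, and we extend it to $\bar b'$. Then $g(\bar b')\equiv_{\bar e}\bar b$, so $g(\bar b')\equiv_{\bar eE}\bar b$. Hence $\bar b'\bar e'\equiv_E\bar b\bar e$.

For (4), define $A_s'$ and $C'$ from the second system. Let $D$ isolate $D_s$ over $A_s$. By (4) for the proper subsets of $s$, it isolates $D_s$ over $A_s'$, and so over $C'$ by \eqref{tv}. Let $E\subseteq A_s'$ isolate $D_sE_s$ over $C'$. Add $D$ and $E$ to the sets indexed by proper subsets of $s$, and take $g$ from the induction hypothesis. Since $g$ fixes $D$, the map $g\cup\id_{D_s}$ is elementary. Its restriction to $E\cup D_s$ has values in $M_s$. Extend that restriction to $E_s$ with values in $M_s$, and apply Remark \ref{iso}(2).
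\end{proof}

Taking $w=t$ in (1), we see that $a_i\notin M_t$ whenever $i\notin t$.

\begin{corollary}[Uniqueness]\label{unique}
Let $(M_s),\bar a$ and $(M_s'),\bar a'$ be atomic systems on the same $\Sigma$ and at the same level. There are isomorphisms $f_s:M_s\cong M_s'$ with $f_t\subseteq f_s$ for $t\subseteq s$ and $f_s(a_i)=a_i'$ for $i\in s$.
\end{corollary}

\begin{proof}
Use induction on $|s|$. Saturation gives $f_\emptyset$. For $s\neq\emptyset$, Proposition \ref{systems}(2) shows that the earlier maps define a locally elementary bijection from $A_s$ onto $A_s'$. Apply Lemma \ref{prime}(2).
\end{proof}

\begin{theorem}[Existence]\label{exist}
For every $n<\omega$ there is an atomic system on $\mathcal P(n)$ at level $\mu_0$.
\end{theorem}

\begin{proof}
We prove the following for each nonempty $\Sigma\subseteq\mathcal P(n)$ closed under subsets, by induction on $|\Sigma|$.
\begin{quote}
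For every $j$ there are a padded blueprint $\Phi$, padded parts $M_s$ for $s\in\Sigma$ with $D_*\subseteq M_\emptyset(\emptyset)$, and an $n$-tuple $\bar a\subseteq\Phi(\emptyset)$, such that $(M_s(I))_{s\in\Sigma},\bar a$ is an atomic system whenever $I$ is admissible and $|I|$ is a level at most $\mu_j$.
\end{quote}

For $\Sigma=\{\emptyset\}$, choose saturated models $N_0\sub\cdots\sub N_n$ of cardinality $\mu_0$ in $\C=\Psi(\lambda)$, with $a_i\in P\cap N_{i+1}\setminus N_i$. Name them, name the elements of $D_*\cup\bar a$, stretch along an ordering of $N_0$, and compose with $Q$. For admissible $I$ of any level, the models $N_i(I)$ are saturated by Lemma \ref{basic}(3). They witness that $\bar a$ is independent over $M_\emptyset(I)=N_0(I)$.

Suppose that $s\notin\Sigma$ and all proper subsets of $s$ are in $\Sigma$. Take a blueprint for $\Sigma$ and $j+1$, and let $A$ be the part $A_s$. We check that $A$ is well behaved at each level up to $\mu_{j+1}$. Corollary \ref{unique} and Proposition \ref{systems}(2) give (W2), and Proposition \ref{systems}(4) gives (W3). For (W1), let $f$ be the union of the maps and $J$ the union of the orders. Then $f$ is injective and is a $\K$-embedding on each $M_t(J)$, $t\subsetneq s$. For $i\in s$, the element $f(a_i)$ lies in $P$ and outside the saturated model $f(M_{s\cap i}(J))$. So $\langle f(a_i)\mid i\in s\rangle$ is independent over $f(M_\emptyset(J))$, and Proposition \ref{systems}(2) shows that $f$ is locally elementary.

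Now apply Theorem \ref{step}. The blueprint $\Phi^*$ has the parts $M_t\circ J^*$ for $t\in\Sigma$, and we take $N^*$ as the part for $s$. Its values at the relevant orders are saturated by Lemma \ref{basic}(3). Composing with $Q$ gives the statement for $\Sigma\cup\{s\}$ and $j$.
\end{proof}

From here on the level is $\mu_0$. In a model of cardinality greater than $\lambda$, types are computed in ambient $\K$-submodels. The choice of submodel does not matter, since any two lie in a third. A \emph{system of length $\alpha$} is an atomic system on the finite subsets of the ordinal $\alpha$. Its models are directed, so their union is a model, of cardinality $\mu_0+|\alpha|$.

\begin{corollary}\label{continue}
Let $\|N\|\geq\lambda$. Suppose that $N$ contains a system of length $\alpha$, and that $a\in P\cap N$ lies outside its union. Then the system extends inside $N$ to one of length $\alpha+1$ with $a_\alpha=a$.
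\end{corollary}

\begin{proof}
The family remains independent because $a\notin M_u$ for each finite $u\subseteq\alpha$. We choose $M_s$, for $\alpha\in s$, by induction on $|s|$. By Theorem \ref{exist} there is an atomic system $(M_t')$ on $\mathcal P(s)$. Corollary \ref{unique} and Proposition \ref{systems}(2) give a locally elementary bijection from $A_s'$ onto $A_s$. By Lemma \ref{prime}(1) it extends to a $\K$-embedding of $M_s'$ into $N$. The image is saturated and atomic over $A_s$.
\end{proof}

\section{Vaughtian pairs}

Vaughtian pairs are usually excluded by building a chain whose length is a successor categoricity cardinal. Atomic systems let us work with $\lambda$ directly, whatever its cofinality.

\begin{theorem}\label{vp}
If $D_*\subseteq N^0\sub N^1$, $\|N^0\|\geq\lambda$ and $P\cap N^1\subseteq N^0$, then $N^0=N^1$.
\end{theorem}

\begin{proof}
Suppose that $c\in N^1\setminus N^0$. By a L\"owenheim--Skolem argument we may assume that both models have cardinality $\lambda$. Write $N^1=\Psi(\lambda)$, name $N^0$, $c$ and the elements of $D_*$, and stretch along an ordering of $N^0$. This gives blueprints $\Phi^0\subseteq\Phi^1$. Membership in $P$ depends only on the pattern of an element together with $D_*$, so $P\cap\Phi^1(I)\subseteq\Phi^0(I)$ for every $I$. Put $M=\Phi^0(\mu_0)$ and $N=\Phi^1(\mu_0)$. Both are saturated, $c\in N\setminus M$, and $P\cap N\subseteq M$.

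By Remark \ref{many}(2), $P$ has $\lambda$ elements in $\Phi^1(\mu_0+\lambda)$. So Corollary \ref{continue} gives a system of length $\lambda$ with $M_\emptyset=M$. Its union is an ambient model and therefore realizes the type of $N$ over $M$. We may thus assume that $c\in M_u$ for some finite $u\subseteq\lambda$. Let $\bar a=\langle a_i\mid i\in u\rangle$. By Proposition \ref{systems}(3), there is a small $D\subseteq M$ such that $D\cup\bar a$ isolates $c$ over $M\cup\bar a$. Since $c\notin M$, it follows that
\begin{equation}\label{omit}
c'\bar a\not\equiv_Dc\bar a\quad\text{for all }c'\in M .
\end{equation}

Let $\kappa=|D|+\LS(\K)$. By induction on $i<h(\kappa)$, use saturation to choose
\begin{enumerate}
\item $c_i\in M$ realizing the type of $c$ over $D\cup\bigcup_{k<i}\bar d_k$;
\item $\bar d_i\subseteq N$ realizing the type of $\bar a$ over $D\cup\{c\}\cup\{c_k\mid k\leq i\}$.
\end{enumerate}
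The induction can continue because $\bar d_i\subseteq P\cap N\subseteq M$. If $k<i$, then $c_i\bar d_k\equiv_Dc\bar d_k\equiv_Dc\bar a$. If $k\geq i$, then $c_i\bar d_k\equiv_Dc_i\bar a\not\equiv_Dc\bar a$ by \eqref{omit}.

Represent the ambient model as $\Psi(\lambda)$, name the elements of $D\cup\{c\}\cup\bar a$ and the two sequences, and stretch along their index set. For every linear order $L$ with $|L|\leq\lambda$ we get an ambient model containing $c_i,\bar d_i$ for $i\in L$, such that $c_i\bar d_k\equiv_Dc\bar a$ iff $k<i$. Choose $L$ of cardinality $\kappa^+$ with a dense subset $L_0$ of cardinality $\kappa$. The $c_i$ realize $\kappa^+$ types over $D\cup\bigcup_{k\in L_0}\bar d_k$, contradicting \eqref{stable}.
\end{proof}

\section{The main result}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{good}, all the preceding results apply. Let $\kappa>\lambda$. The model $\Psi(\kappa)$ shows that $\K_\kappa$ is nonempty.

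Let $N\in\K_\kappa$. Inside an ambient submodel of $N$, choose a copy of $D_*$ and a saturated model $M_\emptyset$ of cardinality $\mu_0$ containing it. Well-order $P\cap N$ in order type at most $\kappa$. We build a system of length $\kappa$ in $N$, writing $N_\alpha$ for the union of its part of length $\alpha$.

For $\alpha<\kappa$, the model $N_\alpha$ lies in a proper $\K$-submodel of $N$ of cardinality $\lambda+|\alpha|$. By Theorem \ref{vp}, some element of $P\cap N$ is outside $N_\alpha$. Let $a_\alpha$ be the first such element, and apply Corollary \ref{continue}. Take unions at limit stages. After $\kappa$ steps, $P\cap N\subseteq N_\kappa$, so $N_\kappa=N$ by Theorem \ref{vp}.

Thus every model of cardinality $\kappa$ is the union of a system of length $\kappa$. By Corollary \ref{unique}, any two such unions are isomorphic.
\end{proof}

\section{Classes with amalgamation}\label{s:ap}

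With amalgamation, the upward transfer can be combined with two known results.

\begin{fact}[Shelah \cite{Sh394}]\label{down}
Let $\K$ have amalgamation, joint embedding and no maximal models, and let $H_2=h(h(\LS(\K)))$. If $\K$ is categorical in a successor $\theta>H_2$, then it is categorical in every cardinal in $[H_2,\theta]$.
\end{fact}

\begin{fact}[Vasey \cite{Va1}]\label{vasey}
Let $\K$ be an $\LS(\K)$-tame AEC with amalgamation and arbitrarily large models, categorical in some $\lambda_0>\LS(\K)$.
\begin{enumerate}
\item $\K$ is categorical in $\beth_\delta$ for every nonzero $\delta$ divisible by $(2^{\LS(\K)})^+$.
\item If $\K$ is also categorical in a successor $\theta>\lambda_0$, then it is categorical in every cardinal in $[\lambda_0,\theta]$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{ap}]
(1) By Theorem \ref{main}(c), $\K$ is categorical in all sufficiently large successors. Under amalgamation, joint embeddability is an equivalence relation whose classes are AECs. Any class with a model of cardinality at least $h(\LS(\K))$ has one of cardinality $\lambda$, so there is exactly one such class. Apply Fact \ref{down} to it.

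(2) Discarding the models of cardinality less than $\chi$, we may assume that $\LS(\K)=\chi$. By Fact \ref{vasey}(1), $\K$ is categorical in $h(\chi)$ and in $\Lambda(\K)=\beth_{\Lambda(\K)}$. By Theorem \ref{main}(c), it is categorical in all sufficiently large successors. Now apply Fact \ref{vasey}(2) with $\lambda_0=\min\{\lambda,h(\chi)\}$.
\end{proof}

\begin{thebibliography}{Sh394}

\bibitem[Ba]{Ba} J. T. Baldwin, \emph{Categoricity}, University Lecture Series 50, American Mathematical Society, 2009.

\bibitem[Bo]{Bo} W. Boney, Tameness from large cardinal axioms, \emph{J. Symb. Log.} 79 (2014), 1092--1119.

\bibitem[BoVa]{BoVa} W. Boney and S. Vasey, Categoricity and infinitary logics, arXiv:1508.03316.

\bibitem[Es]{Es} C. Esp\'indola, A complete classification of categoricity spectra of accessible categories with directed colimits, preprint, 2023.

\bibitem[GrVa]{GrVa} R. Grossberg and M. VanDieren, Categoricity from one successor cardinal in tame abstract elementary classes, \emph{J. Math. Log.} 6 (2006), 181--201.

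\bibitem[Mo]{Mo} M. Morley, Omitting classes of elements, in \emph{The Theory of Models}, North-Holland, 1965, 265--273.

\bibitem[OA1]{OA1} OpenAI, Eventual categoricity for abstract elementary classes, preprint, September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, A CH obstruction to a prescribed categoricity threshold, preprint, September 2026, github.com/openai/math.

\bibitem[Sh87b]{Sh87} S. Shelah, Classification theory for nonelementary classes I: the number of uncountable models of $\psi\in L_{\omega_1,\omega}$, Part B, \emph{Israel J. Math.} 46 (1983), 241--273.

\bibitem[Sh90]{Sh90} S. Shelah, \emph{Classification Theory and the Number of Nonisomorphic Models}, 2nd ed., North-Holland, 1990.

\bibitem[Sh394]{Sh394} S. Shelah, Categoricity for abstract classes with amalgamation, \emph{Ann. Pure Appl. Logic} 98 (1999), 261--294.

\bibitem[Sh09]{Sh09} S. Shelah, \emph{Classification Theory for Abstract Elementary Classes}, College Publications, 2009.

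\bibitem[ShVa]{ShVa} S. Shelah and S. Vasey, Categoricity and multidimensional diagrams, \emph{J. Eur. Math. Soc.} 26 (2024), 2301--2372.

\bibitem[Va1]{Va1} S. Vasey, Downward categoricity from a successor inside a good frame, \emph{Ann. Pure Appl. Logic} 168 (2017), 651--692.

\bibitem[Va2]{Va2} S. Vasey, Saturation and solvability in abstract elementary classes with amalgamation, \emph{Arch. Math. Logic} 56 (2017), 671--690.

\bibitem[Va3]{Va3} S. Vasey, The categoricity spectrum of large abstract elementary classes, \emph{Selecta Math.} 25 (2019), article 65.

\end{thebibliography}

\end{document}
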